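\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\def\cc{\curvearrowright}
\def\Z{\mathbb Z}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cJ{\mathcal J}
\def\cE{\mathcal E}
\def\cL{\mathcal L}

\begin{document}
\title{Orbit equivalence of coinduced actions over free products and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_i\cc X_i$ ($i=1,2$) be essentially free, probability measure-preserving actions of infinite groups and let $H$ be a nontrivial group. We prove that the coinduced actions of $G_1*H$ and $G_2*H$ are orbit equivalent (OE) whenever the actions $G_i\cc X_i\times[0,1]^{G_i}$ are OE. This weakens the hypothesis of a theorem of Bowen to one that is also necessary for a large class of groups. We prove a second coinduction theorem for groups obtained by attaching a handle. As applications, all nontrivial Bernoulli shifts over a finitely generated group with more than one end are OE, and the Bernoulli shifts over a closed hyperbolic surface group are OE to those over a free group.
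\end{abstract}

\noindent{\bf Keywords}: coinduced actions, orbit equivalence, Bernoulli shifts, surface groups.\\
{\bf MSC}: 37A20

\section{Introduction}

All groups in this paper are countable. Two probability measure-preserving (p.m.p.) actions are {\em orbit equivalent} (OE) if some isomorphism of the underlying measure spaces takes almost every orbit onto an orbit. The {\em Bernoulli shift} over $G$ with base a standard probability space $K$ is the shift action on the product space $K^G$. It is {\em nontrivial} if the measure on $K$ is not a point mass.

Whether orbit equivalence remembers the entropy of the base depends on the group. For infinite amenable groups it does not [Dy59, OW80]. For $\mathrm{SL}_3(\Z)$ and many other groups it does, by Popa's superrigidity theorems and sofic entropy theory [Po06, Bo10, BT18].

Bowen [Bo11a] found the first nonamenable groups whose nontrivial Bernoulli shifts are all OE, namely the free products $G*H$ with $G$ infinite amenable. He later showed that Bernoulli shifts over nonabelian free groups of different finite ranks are stably OE [Bo11b], and that properly ergodic Markov chains over a free group are OE to Bernoulli shifts [Bo17]. Meesschaert, Raum and Vaes [MRV13] simplified the proofs in [Bo11a, Bo11b] and treated certain factors of Bernoulli shifts. In each of these results the group has an infinite amenable free factor. We remove that requirement.

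\begin{thm}\label{thm:ends}
Let $\Gamma$ be an amalgam $G*_CH$ with $G\ne C\ne H$, or an HNN extension $G*_C$, where $C$ is finite. Then all nontrivial Bernoulli shifts over $\Gamma$ are OE.
\end{thm}

This covers every free product of two nontrivial groups, such as $\mathrm{SL}_3(\Z)*\mathrm{SL}_3(\Z)$. By Stallings' theorem it covers every finitely generated group with more than one end. The next result concerns groups with one end.

\begin{thm}\label{thm:surface}
Let $\Sigma$ be a closed connected surface, orientable or not, of Euler characteristic $\chi<0$. Every nontrivial Bernoulli shift over $\pi_1(\Sigma)$ is OE to every nontrivial Bernoulli shift over the free group of rank $1-\chi$.
\end{thm}

This answers the surface group case of the first question in [Bo17, \S1.1]. These Bernoulli shifts were known to be treeable [CGMT21], and hence OE to {\em some} action of a free group [Hj06]. The new point is that this action can be taken to be Bernoulli. Shlyakhtenko [Sh26] recently proved the analogous statement for group von Neumann algebras. We do not use his result.

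One would like to know whether any two infinite groups whose Bernoulli shifts are treeable and of equal cost have OE Bernoulli shifts. We do not settle this. Our proof uses a Markov property of an explicit tiling, for which we have no substitute in a general treeable group.

\subsection{Statement of results}

\begin{defn}
Let $G<\Gamma$ and let $G\cc X$ be p.m.p. Consider the functions $f:\Gamma\to X$ with $f(\gamma g)=g^{-1}f(\gamma)$ for $\gamma\in\Gamma$, $g\in G$. Give this space the measure under which the values of $f$ at a set of coset representatives are independent samples from $X$. The {\em coinduced action} is $(\gamma f)(\gamma')=f(\gamma^{-1}\gamma')$.
\end{defn}

Coinduction commutes with direct products and takes $K^G$ to $K^\Gamma$. If $G$ has infinite index, the coinduced action is ergodic, because any finite set of cosets can be moved off itself. Our starting point is the following.

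\begin{thm}[{[Bo11a]}]\label{thm:bowen}
If $G_1\cc X_1$ and $G_2\cc X_2$ are OE, essentially free, p.m.p. actions, then for any group $H$ the coinduced actions of $G_1*H$ and $G_2*H$ are OE.
\end{thm}

\begin{thm}\label{thm:main}
Let $G_1\cc X_1$ and $G_2\cc X_2$ be essentially free p.m.p. actions of infinite groups, and let $H$ be nontrivial. If
\begin{equation}\label{eq:hyp}
G_1\cc X_1\times[0,1]^{G_1}\quad\text{and}\quad G_2\cc X_2\times[0,1]^{G_2}\quad\text{are OE},
\end{equation}
then the actions of $G_1*H$ and $G_2*H$ coinduced from $X_1$ and $X_2$ are OE. The converse holds if $X_1,X_2$ are ergodic and $G_1,G_2,H$ are nonamenable with vanishing first $\ell^2$-Betti number.
\end{thm}

Condition (\ref{eq:hyp}) follows from orbit equivalence of $X_1$ and $X_2$. It is strictly weaker, as two Bernoulli shifts of different entropies over $\mathrm{SL}_3(\Z)$ show. Our second coinduction theorem concerns an amalgam over an infinite subgroup.

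\begin{thm}\label{thm:handle}
Let $c$ be an element of infinite order in a group $\Lambda$, and let
$$\Gamma=\langle\Lambda,a,b\mid aba^{-1}b^{-1}=c\rangle.$$
Let $\Lambda\cc W$ be an ergodic p.m.p. action and let $K$ be nontrivial. Then the actions of $\Gamma$ and of $\Lambda*\Z$ coinduced from $\Lambda\cc W\times K^\Lambda$ are OE.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The surface $\Sigma$ is the connected sum of a torus and a closed surface other than the sphere. So $\pi_1(\Sigma)$ has the form above, with $\Lambda$ free of rank $-\chi$. Apply Theorem \ref{thm:handle} with $W$ a point, and then Theorem \ref{thm:ends} to $\Lambda*\Z$.
\end{proof}

We will use two classical results. First, nontrivial factors of Bernoulli shifts over $\Z$ are Bernoulli [Or74]. Second, over a group with an element of infinite order, Bernoulli shifts of equal base entropy are measurably conjugate [Or74, St75]. We call the latter the Ornstein--Stepin theorem.

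\subsection{The idea behind the construction}

This subsection is informal. Picture an orbit of a coinduced action as a tree of independent blocks joined by edges. The ends of these edges can be slid within the blocks without affecting the orbits or the independence. If we slide until each edge starts where another one ends, the edges form bi-infinite lines. These lines are an amenable free factor of the orbit relation, even if the group has no such factor. Dye's theorem then lets us hide any amount of entropy in them.

An orbit of a surface group is a tiled plane. Cutting it along a one-ended dual forest leaves a tree, but the two halves of this tree share an infinite border and are far from independent. We therefore cut the plane into many pieces and close the cuts in stages. Each stage closes only finite portions of the cuts. The pieces being joined then share only finitely much data, and Dye's theorem removes this dependence. No stage disturbs the earlier ones, so we can pass to the union.

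Several ingredients come from earlier work. Sliding is due to Gaboriau [Ga00]. The use of Dye's theorem along lines is from [Bo11a, Bo17]. Tucker-Drob and Wr\'obel [TW24] showed that a relation with an essential splitting has an aperiodic amenable free factor; here we need the factor to be in probabilistically independent position as well. That the commutator generates a measure free factor is due to Gaboriau [Ga05], and one-ended dual forests are the main tool of [CGMT21].

\subsection{Organization}

In \S\ref{sec:glue} we define a gluing operation on equivalence relations. In \S\ref{sec:normal} we reduce gluings to a normal form. Theorems \ref{thm:ends} and \ref{thm:main} are proven in \S\ref{sec:split}, and Theorem \ref{thm:handle} in \S\ref{sec:handle}.

\section{Gluing equivalence relations}\label{sec:glue}

Null sets are ignored. A {\em relation} is a Borel equivalence relation with countable classes that preserves a finite measure on a standard Borel space. We write $[[\cS]]$ for the set of Borel partial bijections whose graphs lie in $\cS$. A {\em factor map} of relations is a measure-preserving map taking each class bijectively onto a class. Partial bijections lift uniquely through factor maps. We need two standard facts.

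\begin{itemize}
\item[(F1)] If $A$ and $B$ meet every $\cS$-invariant set in equal measure, then some element of $[[\cS]]$ maps $A$ onto $B$. Indeed, a maximal partial bijection from $A$ to $B$ leaves remainders with disjoint saturations, and these must be null.
\item[(F2)] Consider two essentially free ergodic $\Z$-actions, with countable partitions $\{Y_i\}$, $\{Y_i'\}$ such that $Y_i$ and $Y_i'$ have equal measure. Then some orbit equivalence takes each $Y_i$ to $Y_i'$. This is Dye's theorem [Dy59] followed by (F1).
\end{itemize}

Let $\cS$ be a relation on a nonatomic probability space $(Z,\zeta)$. A {\em relation over $\cS$} is a relation $\cR$ together with a subrelation $\cR^\circ$ on the same space and a factor map $\rho$ from $\cR^\circ$ to $\cS$. We write $\cong_\cS$ for an isomorphism respecting $\cR^\circ$ and $\rho$. A relation over $\cR$ is then also a relation over $\cS$.

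\begin{defn}
A {\em connector} for $\cS$ is a relation $\cJ$ on a finite measure space $(Y,\eta)$, with a countable partition $Y=\bigsqcup_iY_i$ into {\em types} and with {\em port sets} $A_i\subset Z$ such that $\zeta(A_i)=\eta(Y_i)>0$. The port sets may overlap. A {\em port of type $i$} is a pair $(z,i)$ with $z\in A_i$.

Build a random tree as follows, making all choices independently. Choose a root $z$ with law $\zeta$ and take a copy of its $\cS$-class. Copies of $\cS$-classes are called {\em blocks}. At each unused port of type $i$, choose $y$ with law $\eta(\cdot|Y_i)$ and attach a copy of its $\cJ$-class by identifying $y$ with the port. Copies of $\cJ$-classes are called {\em joints}. At each other point of the joint, of type $j$ say, choose $z'$ with law $\zeta(\cdot|A_j)$ and attach a new block through its port $(z',j)$. Continue indefinitely.

The {\em gluing} $\cS\star\cJ$ is the relation on the space of outcomes given by moving the root to any point of any block.
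\end{defn}

Fix countable generating families of partial bijections for $\cS$ and $\cJ$. Each point of the tree then has an {\em address}, a finite word in these generators and the types. This makes the space of outcomes standard Borel. Since $\zeta$ is nonatomic, distinct points of blocks carry distinct elements of $Z$, so they give distinct rooted trees.

Moving the root within its block preserves the measure because $\cS$ does. Each port divides the tree into two {\em halves}. Seen from a port of type $i$, the halves are independent and have the same law as if the construction had started from a point of $Y_i$. Hence moving across a joint preserves the measure because $\cJ$ does. Thus $\cS\star\cJ$ is a relation over $\cS$: the classes of $\cR^\circ$ are the blocks, and $\rho$ reads the root.

Two kinds of connector will be used repeatedly.

\begin{itemize}
\item If $\zeta(A)=\zeta(B)>0$, the {\em edge connector} $\cE(A,B)$ has a single class of two points, with port sets $A$ and $B$. Its joints are edges directed from $A$ to $B$. If $\cS$ comes from a free action of $\Lambda$, then $\cS\star\cE(Z,Z)$ is the orbit relation of the coinduced action of $\Lambda*\Z$.
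\item A {\em label connector} has one-point classes. Gluing it puts independent labels on the ports. With one type, port set $Z$ and $Y=K$, we obtain the {\em Bernoulli extension} of $\cS$ with base $K$. If $\cS$ comes from a free action of $\Gamma$, this is the orbit relation of $\Gamma\cc Z\times K^\Gamma$.
\end{itemize}

\begin{lem}\label{lem:rules}
The following operations do not change a gluing, up to $\cong_\cS$.
\begin{enumerate}
\item[(a)] {\em Sliding.} Replace $A_i$ by $\theta_i(A_i)$, where $\theta_i\in[[\cS]]$ has domain $A_i$. One may also replace $\cJ$ by an isomorphic relation, preserving types.
\item[(b)] {\em Gluing in stages.} Replace $\cS\star(\cJ_1\sqcup\cJ_2)$ by $(\cS\star\cJ_1)\star\cJ_2$, pulling back the port sets of $\cJ_2$ by $\rho$.
\item[(c)] {\em Splitting port sets.} Given countable partitions $A_i=\bigsqcup_kA_{ik}$, extend $\cJ$ by giving each point of type $i$ an independent label, equal to $k$ with probability $\zeta(A_{ik})/\zeta(A_i)$. Use the types $(i,k)$ and the port sets $A_{ik}$.
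\item[(d)] {\em Splitting types.} Given countable partitions $Y_i=\bigsqcup_kY_{ik}$, extend $\cS$ by giving each port of type $i$ an independent label, equal to $k$ with probability $\eta(Y_{ik})/\eta(Y_i)$. Attach the type $Y_{ik}$ at the ports so labelled.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), move each attachment within its block by $\theta_i$. This map takes $\zeta(\cdot|A_i)$ to $\zeta(\cdot|\theta_iA_i)$, so the resulting tree has the required law. The other operations only reorder the sampling. In (b), we sample a whole component of blocks and $\cJ_1$-joints before its $\cJ_2$-joints. In (c), along with a joint we sample which $A_{ik}$ contains each adjacent port. In (d), along with a block we sample which $Y_{ik}$ contains the point attached at each of its ports.
\end{proof}

\begin{lem}\label{lem:ergodic}
In $\cS\star\cJ$, an $\cR^\circ$-invariant set lying over the infinite $\cS$-classes is the preimage of an $\cS$-invariant set. In particular, if $\cS$ is ergodic then so is $\cS\star\cJ$.
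\end{lem}

\begin{proof}
We may work over the infinite classes. Let $E$ be invariant and let $q(z)$ be its conditional probability given the root $z$. Then $q$ is $\cS$-invariant. Approximate $E$ by a set $E'$ that depends only on $z$ and on what is attached at finitely many addresses in the root block. Choose an aperiodic bijection $T\in[[\cS]]$ and lift it. For large $n$, the sets $E'$ and $T^{-n}E'$ involve disjoint sets of points for most $z$, and are then conditionally independent given $z$. Since $E=E\cap T^{-n}E$, it follows that $q=q^2$.
\end{proof}

The next lemma recognizes a gluing inside a given relation.

\begin{lem}\label{lem:recognize}
Let $\cR$ be a relation over $\cS$ on a space $X$, and let $\cJ$ be a connector. Call the $\cR^\circ$-classes blocks, and call $(x,i)$ a port if $\rho(x)\in A_i$. Suppose the space of ports carries a relation with a type-preserving factor map onto $\cJ$. Call its classes joints, and suppose each joint lies in one $\cR$-class. Assume:
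\begin{enumerate}
\item[(i)] in each $\cR$-class the blocks and joints form a tree, with the ports as edges;
\item[(ii)] this tree, labelled by $Z$ and $Y$ and rooted at $x$, determines $x$;
\item[(iii)] for each $i$, the two labelled halves at a random port of type $i$ are independent.
\end{enumerate}
Then $\cR\cong_\cS\cS\star\cJ$.
\end{lem}

\begin{proof}
By (i) and (ii), it suffices to show that the labelled tree has the correct law. Reveal its blocks and joints one at a time, ordering the addresses so that prefixes come first. The map from $x$ to the port at a given address is a measure-preserving partial bijection. Its range, and everything revealed before crossing that port, are determined by the half containing $x$. By (iii), the next block or joint is therefore independent of what has been revealed, given the type $i$ of the port. Its law is $\zeta(\cdot|A_i)$ or $\eta(\cdot|Y_i)$, as required.
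\end{proof}

In applications, $\cS$ arises as follows. Let $\Gamma\cc X$ be free, and identify the orbit of $x$ with $\Gamma$ by $\gamma\mapsto\gamma^{-1}x$. Suppose $\Gamma$ is equivariantly partitioned into infinite blocks carrying some data, and let $\rho(x)$ be the block $V\ni e$ with its data. Suppose no nontrivial translation fixes $\rho(x)$. Then the translations by $v^{-1}$, $v\in V$, define a relation $\cS$ on the space of values of $\rho$, and $\rho$ is a factor map. This space is nonatomic because the classes are infinite.

\section{A normal form}\label{sec:normal}

\begin{lem}\label{lem:lines}
Let $U\subset Z$ have positive measure. Let $\{A_n\}$ and $\{B_n\}$ be countable partitions of $U$ that are independent under $\zeta(\cdot|U)$, with $\zeta(A_n)=\zeta(B_n)>0$. Let $\cL$ be a label connector, possibly empty, whose port sets lie in $U$. Then
$$\cS\star\Big(\cL\sqcup\bigsqcup_n\cE(A_n,B_n)\Big)\cong_\cS\cS\star\cE(U,U).$$
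\end{lem}

\begin{proof}
The port sets of $\cL$ have finite total measure, so almost every point lies in finitely many of them. Hence there is a countable partition $\{U_i\}$ of $U$, into at least two sets of positive measure, which refines $\{A_n\}$, $\{B_n\}$ and these port sets.

On the left side, each point over $U$ has exactly one outgoing and one incoming edge. So the edges form bi-infinite lines. Along a line, record the index $i$ and the labels of each point. Because the two partitions are independent, the indices $n$ of successive edges are i.i.d. Given these, the data at the points are independent, with laws depending only on the two adjacent edges. The recorded process is thus a nontrivial factor of an i.i.d. process, so its shift is ergodic and essentially free.

Let $\cJ$ be the orbit relation of this shift, scaled to have mass $\zeta(U)$. Give it the types $i$ and the port sets $U_i$. Given the recorded process, the points of a line are independent with laws $\zeta(\cdot|U_i)$. Therefore the left side is $\cS\star\cJ$, with the lines as joints.

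The same argument, with the same partition $\{U_i\}$, writes the right side as $\cS\star\cJ'$. By (F2), $\cJ$ and $\cJ'$ are isomorphic by a map preserving types. Apply Lemma \ref{lem:rules}(a).
\end{proof}

If $\cS$ is ergodic and $0<\kappa\le1$, put $\cS[\kappa]=\cS\star\cE(U,U)$, where $\zeta(U)=\kappa$. By sliding, this does not depend on $U$.

Call a connector {\em discrete} if $Y$ is countable and every class is finite with at least two points. Its {\em cost} is $\sum_Q(|Q|-1)m_Q$, where $Q$ runs over the classes and $m_Q$ is the mass of a point of $Q$.

\begin{prop}\label{prop:normal}
Let $\cS$ be ergodic, let $\cJ$ be a discrete connector of cost $\kappa\in(0,1]$, and let $\cL$ be a label connector, possibly empty. Then $\cS\star(\cJ\sqcup\cL)\cong_\cS\cS[\kappa]$.
\end{prop}

\begin{proof}
Use (b) and (d) of Lemma \ref{lem:rules} to split the types of $\cJ$ into single points. We obtain $(\cS\star\cL')\star\cJ$ for a label connector $\cL'$. By Lemma \ref{lem:ergodic}, $\cS\star\cL'$ is ergodic, so we can slide the new port sets to sets pulled back from $Z$. The gluing is now $\cS\star(\cL'\sqcup\cJ)$, and each type of $\cJ$ is a single point.

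A class of $\cJ$ with port sets $A_0,\dots,A_k$ can be replaced by the connectors $\cE(A_0,A_j)$, $1\le j\le k$. Indeed, both versions join $k+1$ independent blocks through these port sets. So we may replace $\cJ$ by $\bigsqcup_n\cE(A_n,B_n)$, where $\sum_n\zeta(A_n)=\kappa$.

Slide $\{A_n\}$ and $\{B_n\}$ to independent partitions of a set $U$ of measure $\kappa$. Split the port sets of $\cL'$ into sets of measure at most $\kappa$ and slide them into $U$. Now apply Lemma \ref{lem:lines}.
\end{proof}

\begin{prop}\label{prop:absorb}
Suppose $\cR=\cS\star\cE(A,B)$ is ergodic, and that with positive probability an $\cS$-class is infinite and meets both $A$ and $B$. Then $\cR$ is isomorphic to each of its Bernoulli extensions.
\end{prop}

\begin{proof}
Some element of $[[\cS]]$ maps a set $A_1\subset A$ of positive measure, lying in the infinite classes, onto a set $B_1\subset B$. Split the port sets along $A_1$ and $B_1$, and then split the types into single points. This writes $\cR$ as a label extension $\cS'$ of $\cS$ glued along at most four edge connectors.

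One of these, $\cE(A',B')$, consists of the edges from $A_1$ to $B_1$. The sets $A'$ and $B'$ are obtained by keeping each point of $A_1$ and $B_1$, respectively, independently with probability $\zeta(A_1)/\zeta(A)$. By Lemma \ref{lem:ergodic} they meet every $\cS'$-invariant set in equal measure. So by (F1) we can slide $B'$ onto $A'$. Gluing the other edges first, we obtain $\cR\cong\cS''\star\cE(U,U)$ for some $\cS''$ and $U$.

By Lemma \ref{lem:lines}, $\cR$ is isomorphic to its extension by uniform $[0,1]$-labels on $U$. This extension is isomorphic to the Bernoulli extension with base $[0,1]$. To see this, partition the complement of $U$ into finitely many sets of measure at most that of $U$, and slide their labels into $U$, using ergodicity of $\cR$. Each point of $U$ then has a finite nonempty tuple of uniform labels, which is equivalent to one uniform label. Finally, $[0,1]\times K\cong[0,1]$ for every base $K$, so a further Bernoulli extension changes nothing.
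\end{proof}

\section{Splittings over finite subgroups}\label{sec:split}

Let $\Gamma$ be as in Theorem \ref{thm:ends}, and let $T$ be its Bass--Serre tree. Let $o$ be the vertex with stabilizer $G$, and let $\epsilon$ be the edge at $o$ with stabilizer $C$. In the amalgam case choose $h\in H\setminus C$. In the HNN case let $h$ be the stable letter, so that $\epsilon$ joins $o$ to $ho$. The geodesic from $o$ to $ho$ is then $(\epsilon,h\epsilon)$ or $(\epsilon)$, respectively.

\begin{prop}\label{prop:split}
Let $G\cc X$ be p.m.p. Suppose that either
\begin{enumerate}
\item[(1)] $G$ is infinite and acts essentially freely, or
\item[(2)] the vertex groups are finite, $\Gamma$ is nonamenable, and $X=(K_1\times K_2)^G$ with $K_1,K_2$ nontrivial.
\end{enumerate}
Then the coinduced action of $\Gamma$ is OE to its product with any Bernoulli shift.
\end{prop}

\begin{proof}
We will choose a finite set $\Omega\subset\Gamma$ containing $e$ and $h$, and an event $A$ of positive measure which is an intersection of conditions on the individual values $f(\omega)$, $\omega\in\Omega$. Call $\gamma$ {\em marked} if $\gamma^{-1}f\in A$. Let $N$ be the set of $\gamma$ for which $\gamma\Omega o$ has vertices on both sides of $\epsilon$. We will arrange that
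\begin{equation}\label{eq:marker}
\text{if $e$ is marked, then no other element of $N$ is marked.}
\end{equation}

Delete from $T$ the edges $\gamma\epsilon$ with $\gamma$ marked. Put $\gamma$ and $\gamma'$ in the same block if $\gamma o$ and $\gamma'o$ remain connected. If $\gamma$ and $\gamma'$ are marked and $\gamma'\epsilon$ lies between $\gamma o$ and $\gamma ho$, then $\gamma'^{-1}\gamma\in N$, so $\gamma'=\gamma$. Hence the pairs $(\gamma,\gamma h)$ with $\gamma$ marked correspond bijectively to the deleted edges, and they join the blocks into a tree. We take these pairs as joints. The data of a block are the restriction of $f$ to it, together with the locations of its outgoing and incoming ports.

Conditions (i) and (ii) of Lemma \ref{lem:recognize} hold by construction. For (iii), condition on $e$ being marked. The restrictions of $f$ to the two sides of $\epsilon$ remain independent, since $A$ is a product event. The other elements of $N$ are unmarked. Whether $\gamma\notin N$ is marked depends only on $f$ on the side containing $\gamma o$ and $\gamma ho$. So each half is a function of $f$ on its own side, which proves (iii).

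By Proposition \ref{prop:absorb}, it remains to choose $\Omega$ and $A$ so that (\ref{eq:marker}) holds, the blocks are infinite and their data have no translational symmetry, and with positive probability a block has both kinds of port.

\medskip
\noindent{\em Case (1).} Take $\Omega=\{e,h\}$, so that $N\subset C\cup Ch^{-1}$. Since edge stabilizers are finite, there is $g\in G\setminus C$ with $gh^{-1}o\ne ho$. By freeness, there is $P\subset X$ of positive measure such that $P'=g^{-1}P$ and the sets $cP$, $c\in C$, are pairwise disjoint. Let
$$A=\{f: f(e)\in P,\ f(h)\in P'\}.$$
If $e$ is marked and $c\in C$, then $f(c)\in c^{-1}P$. So $ch^{-1}$ is unmarked, and $c$ is unmarked unless $c=e$. This is (\ref{eq:marker}).

The blocks are unions of cosets of $G$, hence infinite. They have no symmetry because the values of $f$ are distinct. With positive probability $f(e)\in P$, $f(h)\in P'$ and $f(gh^{-1})\in P$. In that event $e$ and $gh^{-1}$ are both marked, so the block of $e$ has an outgoing port at $e$ and an incoming port at $g$.

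\medskip
\noindent{\em Case (2).} The coinduced action is the Bernoulli shift $(K_1\times K_2)^\Gamma$. Measure the distance between edges of $T$ by their midpoints, and let $\Omega$ be the finite set of $\gamma$ with $d(\gamma\epsilon,\epsilon)\le3$. Then $N\subset\Omega$. Choose $P\subset K_1$ of measure strictly between $0$ and $1$. Let $A$ be the event that $e$ is the only element of $\Omega$ whose $K_1$-label is in $P$. Then (\ref{eq:marker}) holds, and deleted edges are at distance more than $3$ from each other.

The tree $T$ has no leaves. It is edge-transitive and is not a line, so it has no two adjacent vertices of degree $2$. Looking at an end of a longest path, we see that every finite subtree has two boundary edges within distance $3$. Hence the blocks are infinite. They are determined by the $K_1$-labels, so the $K_2$-labels rule out symmetries.

Finally, choose $\gamma$ so that $\gamma\epsilon$ is far from $\epsilon$, lies on the side of $o$, and separates $\gamma o$ from $o$. With positive probability, $e$ and $\gamma$ are the only elements of a given large finite set whose $K_1$-labels are in $P$. Both are then marked, and $e$ and $\gamma h$ lie in the same block.
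\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
The amenable case is [OW80], so assume $\Gamma$ is nonamenable. If some vertex group is infinite, call it $G$ and apply case (1) to $X=K^G$. Otherwise, use the Ornstein--Stepin theorem to replace $K$ by a product of two nontrivial bases, and apply case (2). In both cases $K^\Gamma$ is OE to $K^\Gamma\times[0,1]^\Gamma\cong[0,1]^\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:split}, the action coinduced from $X_i$ is OE to the action coinduced from $X_i\times[0,1]^{G_i}$. Now apply Theorem \ref{thm:bowen}.

For the converse we use [AG12, Corollary 1.8]. It says the following. Suppose that free p.m.p. actions of $\Gamma_1*\Gamma_2$ and $\Gamma_1'*\Gamma_2'$ are OE, and that all four factors are nonamenable, have vanishing first $\ell^2$-Betti number and act ergodically. Then, after possibly exchanging $\Gamma_1'$ and $\Gamma_2'$, the restrictions to $\Gamma_j$ and $\Gamma_j'$ are OE for $j=1,2$.

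The group $G_i$ acts freely on the cosets of $G_i$ in $G_i*H$ other than $G_i$ itself, and $H$ acts freely on all of them. So the coinduced action restricts to $X_i\times[0,1]^{G_i}$ on $G_i$ and to $[0,1]^H$ on $H$. These restrictions are ergodic. Therefore the two actions in (\ref{eq:hyp}) are either OE to each other or both OE to $H\cc[0,1]^H$. In either case (\ref{eq:hyp}) holds.
\end{proof}

\section{Attaching a handle}\label{sec:handle}

Let $\Gamma$, $\Lambda$, $c$ and $W$ be as in Theorem \ref{thm:handle}. Thus $\Gamma=\Lambda*_{\langle c\rangle}F$, where $F=\langle a,b\rangle$ is free. Fix $0<\delta<1$ and define a probability vector by
$$p_1=1-\delta,\qquad p_n=\frac{\delta}{10}\Big(\frac9{10}\Big)^{n-2}\quad(n\ge2).$$
Its entropy tends to $0$ with $\delta$. Let $X$ be the space of pairs $x=(\ell,f)$, where $\ell:\Gamma\to\{1,2,\dots\}$ is i.i.d. with law $p$, and $f$ is an independent sample from the action coinduced from $W$. Let $\cR$ be the orbit relation of $\Gamma\cc X$.

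\subsection{Tiles and heights}

Form a square complex whose vertices are the cosets $\gamma\Lambda$. Its edges are the pairs $(\gamma,\gamma a)$ and $(\gamma,\gamma b)$, each joining the cosets of its two entries. For every $g\in\Gamma$ there is a square {\em tile}, also denoted $g$, with corners
$$g\Lambda,\qquad ga^{-1}\Lambda,\qquad ga^{-1}b^{-1}\Lambda=gb^{-1}a^{-1}\Lambda,\qquad gb^{-1}\Lambda.$$
Each edge is a side of exactly two tiles. The tile $g$ is adjacent to $ga^{\pm1}$ and $gb^{\pm1}$.

The tiles in a coset of $F$ form a {\em plane}. This is a copy of the tiling of the hyperbolic plane by ideal squares that comes from the once-punctured torus. Its {\em dual tree} is the Cayley tree of $F$, and its vertices correspond to the complementary regions of the dual tree. Distinct planes meet only at vertices, in the pattern of the Bass--Serre tree. We orient the planes equivariantly.

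An oriented bi-infinite line in a dual tree divides the vertices of its plane into a left and a right set. We assign anything attached to the plane at a vertex to the side of that vertex. The only edges of the complex joining the two sides are those crossed by the line.

The sides that $g$ shares with $ga$ and $gb$ are its {\em outgoing} sides, and the other two are {\em incoming}. Every edge is outgoing for exactly one tile, its {\em tail}. The {\em main side} of $g$ is the one shared with $ga$ if $\ell(g)=1$, and the one shared with $gb$ otherwise. The other outgoing side is the {\em spare side}. Define {\em heights} by two rules:
\begin{itemize}
\item the spare side of $g$ has height $\ell(g)$;
\item the height of the main side of $g$ is the maximum of the heights of its other three sides.
\end{itemize}
The tiles from which $g$ is reached by crossing main sides form a Galton--Watson tree. Its offspring law is a sum of independent Bernoulli variables with means $1-\delta$ and $\delta$. This tree is critical and nondegenerate, hence finite. So the heights are well defined and finite.

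The height of a tile is the height of its main side. It is the largest height among the four sides, and it is attained at least twice. Every tile $g$ has height at least $2$, as one sees by going back to the first $k\ge1$ with $\ell(ga^{-k})\ge2$. The {\em record} of $g$ consists of $\ell(g)$ and the heights of its four sides.

\begin{lem}\label{lem:markov}
Let $\sigma$ be a finite path in a dual tree, and call the components of its complement {\em branches}. Given the records of the tiles of $\sigma$, the families of records in different branches are independent.
\end{lem}

\begin{proof}
The height of an edge depends only on the labels on the side of the dual tree containing its tail. To prescribe the records on $\sigma$ is to prescribe $\ell$ on $\sigma$ and the heights of the incoming sides that join $\sigma$ to branches. Each such height depends only on the labels in the corresponding branch. So the labels in different branches remain independent. The records in a branch are determined by its labels and by the height of the edge joining it to $\sigma$.
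\end{proof}

Call two edges of height $n$ adjacent if they are sides of a common tile of height $n$. The connected components for this adjacency are the {\em clusters} of height $n$.

\begin{lem}\label{lem:finite}
Almost surely, all clusters are finite.
\end{lem}

\begin{proof}
Clusters of height $1$ are single edges. Let $n\ge2$ and condition on the function $\min(\ell,n)$. This determines the main sides and the set $D$ of edges of height at least $n$. Call $g$ a {\em source} if $\ell(g)\ge n$. Conditionally, the sources have $\ell=n$ independently with probability $1/10$. For $s\in D$, trace the definition of height backwards to find a source $u(s)$ on the tail side of $s$. We can choose $u(s)$ using only the conditioning, so that $\ell(u(s))$ is at most the height of $s$.

Call a tile a {\em node} if it is a source or has both incoming sides in $D$. Any other tile either has no side in $D$, or has exactly two: one incoming side and its main side.

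An infinite cluster would contain a ray in the dual tree whose edges and tiles all have height $n$. This ray would meet infinitely many nodes. Otherwise it would eventually follow main sides, either backwards, which is impossible, or forwards without meeting a source, which has probability zero.

There are at most $4\cdot3^m$ paths in $D$ that start at a given tile and stop just after their $m$-th interior node. On such a path, each interior node is of one of three kinds:
\begin{itemize}
\item it is a source;
\item it is not a source, and has an incoming side $s\in D$ off the path;
\item it is not a source, and both its incoming sides are on the path.
\end{itemize}
Between two nodes of the third kind lies a tile with both outgoing sides on the path, and this tile is a source. So at least $(m-1)/2$ nodes are of the first two kinds. They supply distinct sources, namely the node itself or $u(s)$. If all tiles of the path have height $n$, all these sources have $\ell=n$. The probability that some such path has this property is therefore at most $4\cdot3^m\cdot10^{-(m-1)/2}$, which tends to $0$.
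\end{proof}

\subsection{Closing the cuts}

For $n\ge0$, an {\em $n$-piece} is a connected component of the graph formed by all vertices and the edges of height at most $n$. We also regard it as a subset of $\Gamma$. Its data are the restriction of $f$ to it and the records of all tiles having a corner in it.

Let $\cR_n\subset\cR$ be the relation of lying in the same $n$-piece, and let $\rho_n(x)$ be the $n$-piece of $e$ with its data. These data include $\ell|_\Lambda$, so almost surely no nontrivial translation fixes them. Thus $\rho_n$ is a factor map from $\cR_n$ to a relation $\cS_n$ on a nonatomic space $Z_n$. Moreover, $\cS_n$ is a relation over $\cS_{n-1}$.

\begin{prop}\label{prop:stage}
For each $n\ge1$ there is a discrete connector $\cJ_n$ of cost $p_n$ such that
$$\cS_n\cong_{\cS_{n-1}}\cS_{n-1}\star\cJ_n.$$
\end{prop}

\begin{proof}
{\em The connector.} View a cluster $Q$ of height $n$ as a finite subtree of a dual tree. Its inner tiles have height $n$. Its leaves, of which there are $k\ge2$, have height greater than $n$. The contour of $Q$ breaks at the leaves into $k$ oriented paths, which we call {\em legs}.

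Explicitly, a leg is an oriented path $(g_0,\dots,g_m)$, $m\ge1$, with the following properties. The edges it crosses have height $n$. The tiles $g_0$ and $g_m$ have height greater than $n$. The other tiles have height $n$, and their sides to the left of the path have height less than $n$.

The left endpoints of the edges crossed by a leg all lie in one $(n-1)$-piece. We attach the leg to this piece at the element $\gamma\in\Gamma$ that is the left endpoint of its first edge. The {\em type} of the leg is the path with the records of its tiles, translated by $\gamma^{-1}$. Every tile of the leg has a corner in the piece. So the event $A_i$ that a leg of type $i$ is attached at $e$ is determined by $\rho_{n-1}$. These events are the port sets.

Let $Y$ be the countable set of clusters, with the records of their tiles and a distinguished leg attached at $e$. The mass of a point of $Y$ is its probability of occurring. The total mass is at most $4$, since a leg is determined by its first oriented edge. Let $\cJ_n$ be the relation of changing the distinguished leg and translating. No nontrivial translation preserves a finite subtree, so the class of $Q$ has $k$ points. They have equal mass by invariance.

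If $Q$ has $r$ inner tiles, it has $r+k-1$ edges. Exactly $r$ of these are main sides, one for each inner tile. So $Q$ contains $k-1$ spare sides. The cost of $\cJ_n$ is therefore the probability that the spare side of the tile $e$ has height $n$, which is $p_n$.

We now apply Lemma \ref{lem:recognize} to $\cS_n$. The blocks are the $(n-1)$-pieces, and the joints are the sets of legs of clusters.

\medskip
\noindent{\em The tree property.} Each edge of a cluster is crossed once in each direction by its legs. So the blocks and joints in an $n$-piece form a connected graph.

Fix a leg $\sigma$ of a cluster $Q$. Each end tile of $\sigma$ has at least two sides of height greater than $n$. Prolong $\sigma$ at both ends through the leftmost such side, and then indefinitely across edges of height greater than $n$. This is possible because the height of a tile is attained twice. Call the resulting line $\tau$. Define $\tau'$ in the same way using the rightmost sides. Left and right always refer to the orientation of $\sigma$.

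The only edges of height at most $n$ crossed by $\tau$ are those crossed by $\sigma$. The only tiles of height at most $n$ on $\tau$ are inner tiles of $Q$. Hence every block, and every cluster of height $n$ other than $Q$, lies entirely on one side of $\tau$. The leg $\sigma$ is attached on the left, and all other legs of $Q$ are attached on the right. The same statements hold for $\tau'$.

So removing the port $\sigma$ disconnects the graph, which proves (i). Moreover, the half containing the block of $\sigma$ has its vertices to the left of $\tau$. The half containing $Q$ has its vertices to the right of $\tau'$. We call these the left and right halves. Condition (ii) holds because the clusters specify the relative positions of the blocks in $\Gamma$.

\medskip
\noindent{\em Independence.} Condition on a leg $\sigma$ of type $i$ being attached at $e$. This amounts to prescribing the records on $\sigma$. Call a branch at $\sigma$ {\em left} if it leaves an inner tile on the left, or leaves an end tile through the side used by $\tau$ or further to the left. Call the remaining branches {\em right}. This division depends only on $i$.

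A tile of the plane of $\sigma$ with a corner to the left of $\tau$ lies on $\sigma$ or in a left branch. Since $\tau$ and $\tau'$ leave each end tile through different sides, a tile with a corner to the right of $\tau'$ lies on $\sigma$ or in a right branch.

For a vertex $v$ of this plane, let its {\em decoration} consist of $f$ on $v$, together with $\ell$ and $f$ on everything attached to the plane at $v$. The decorations are independent of one another and of the labels in the plane.

Explore the left half starting from the port. Within the plane, the exploration reads only records on $\sigma$ and in left branches, and these records determine which vertices of the plane the half contains. Beyond them it reads only the decorations of those vertices. The same holds for the right half, with right branches. The two halves contain disjoint sets of vertices.

Thus, given all the records in the plane, the halves are independent. The conditional law of each depends only on the records in its own branches. By Lemma \ref{lem:markov}, the records in the left branches are independent of those in the right branches. This proves (iii).
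\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:handle}]
We first identify $\cS_0$. The data of the vertex $\Lambda$ consist of $f(e)$ and, for each $\lambda\in\Lambda$, the records of the tiles $\lambda,\lambda a,\lambda b,\lambda ab$. These four records depend only on $\ell|_{\lambda F}$. The resulting process on $\langle c\rangle$ is a nontrivial factor of a Bernoulli shift over $\Z$, hence Bernoulli. The processes on different cosets of $\langle c\rangle$ in $\Lambda$ come from different planes, so they are independent. Thus $\cS_0$ is the orbit relation of $\Lambda\cc W\times M^\Lambda$ for some nontrivial base $M$. In particular, it is ergodic.

By Lemma \ref{lem:ergodic} and Propositions \ref{prop:stage} and \ref{prop:normal}, every $\cS_n$ is ergodic and
$$\cS_n\cong_{\cS_{n-1}}\cS_{n-1}[p_n].$$
Choose $U_n\subset Z_0$ of measure $p_n$, and put $\cE_n=\cE(U_n,U_n)$. Use the preimage of $U_n$ as the port set in $\cS_{n-1}[p_n]$. The edges of this gluing define an element $t_n\in[[\cS_n]]$, which we lift to $X$. By Lemma \ref{lem:rules}(b), the maps $t_1,\dots,t_n$ are the edges of an isomorphism
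$$\cS_n\cong_{\cS_0}\cS_0\star(\cE_1\sqcup\dots\sqcup\cE_n).$$

Now apply Lemma \ref{lem:recognize} to $\cR$, with the $\Lambda$-orbits as blocks and the edges of all the $t_n$ as joints. Every edge of the complex has finite height. Hence $\cR=\bigcup_n\cR_n$, and the maps $\rho_n$ together determine $x$. This gives (i) and (ii). Each half at a port is the increasing union of the corresponding halves at finite stages. These are independent at every stage, which gives (iii). Since $\sum_np_n=1$, Proposition \ref{prop:normal} yields
$$\cR\cong\cS_0\star\bigsqcup_n\cE_n\cong\cS_0[1].$$
The last relation is the orbit relation of the action of $\Lambda*\Z$ coinduced from $W\times M^\Lambda$.

Finally, given $K$, choose $\delta$ so that $p$ has smaller entropy than $K$. By the Ornstein--Stepin theorem, $K^\Lambda$ is the product of the Bernoulli shift with base $p$ and another Bernoulli shift. So the action of $\Gamma$ coinduced from $W\times K^\Lambda$ generates a Bernoulli extension of $\cR\cong\cS_0[1]$. By Proposition \ref{prop:normal}, this extension is isomorphic to $\cS_0[1]$. By Theorem \ref{thm:main}, the actions of $\Lambda*\Z$ coinduced from $W\times M^\Lambda$ and from $W\times K^\Lambda$ are OE. This completes the proof.
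\end{proof}

\end{document}
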